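\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\b%
Q}{\mathbb{Q}}
\end{document}
```

```latex
\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
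\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}

\title[Smooth schemes over $\bZ$ with disconnected real locus]
{Smooth projective schemes over $\bZ$ with disconnected real locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s\geq 2$ be an integer. We construct a smooth projective scheme over $\bZ$ with geometrically connected fibers whose real locus has exactly $s$ connected components. Its generic fiber is unirational over $\bQ$ and rational over every $\bQ_p$, but it is not stably rational. Thus the L\"uroth problem has a negative answer for varieties over $\bQ$ with good reduction everywhere. We also show that, for every prime $p$, the Hasse principle fails for a geometrically rational variety over $\bQ$ with good reduction outside $p$.
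\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a smooth projective scheme over $\bZ$ with geometrically connected fibers. For any field $F$, we write $X_F$ for its base change to $F$. By properness we have $X(\bZ)=X(\bQ)$. We let $\pi_0(X(\bR))$ denote the set of connected components of the compact manifold $X(\bR)$.

It is an old problem to decide which varieties arise as $X_\bQ$ (see \cite{Ma}). The standard examples, such as split toric varieties, split flag varieties and the moduli spaces $\overline{M}_{0,n}$, are rational, and most general results say that something does not occur. Abrashkin \cite{Ab} and Fontaine \cite{Fo} proved that the Hodge numbers $h^{i,j}$ of $X_\bQ$ vanish for $i\neq j$ and $i+j\leq 3$. Schr\"oer \cite{Sc} ruled out Enriques surfaces. More recently, surfaces were studied by Bernasconi, Martin and Patakfalvi \cite{BMP}, and hypersurfaces by Chenevier \cite{Ch}. On the arithmetic side, Poonen \cite{Po} asked whether $X(\bZ)$ is always non-empty. The answers to his question point out that the quadric defined by the $E_8$ lattice is smooth over $\bZ$ and has no real point. Dalawat \cite{Da} then asked whether $X_\bQ$ always satisfies the Hasse principle.

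This paper concerns the L\"uroth problem for these varieties: if $X_\bQ$ is unirational over $\bQ$, must it be rational, or at least stably rational? Two of the classical obstructions are unavailable. Minkowski's theorem forces the Galois action on the geometric Picard group to be trivial, and the theorem of Abrashkin and Fontaine forces $H^3(X(\bC),\bQ)=0$. A third obstruction is the disconnectedness of $X(\bR)$. The $E_8$ quadric shows that this locus can be empty, but we know of no earlier example in which it has more than one component. We show that every number of components occurs.

Recall that $R$-equivalence on $X(\bQ)$ is the equivalence relation generated by identifying two points which lie in the image of $\bP^1(\bQ)$ under a morphism $\bP^1_\bQ\to X_\bQ$. Our main theorem reads as follows.

\begin{thm}\label{main}
Let $s\geq 2$ be an integer. There exists a smooth projective scheme $X$ over $\bZ$, with geometrically connected fibers of dimension $38s-53$, which has the following properties.
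\begin{enumerate}
\item\label{main-real} The manifold $X(\bR)$ has exactly $s$ connected components.
\item\label{main-uni} The variety $X_\bQ$ is unirational over $\bQ$.
\item\label{main-rat} The variety $X_F$ is rational over $F$ whenever $F$ is $\bF_p$, $\bQ_p$ or a totally imaginary number field.
\item\label{main-wa} The variety $X_\bQ$ satisfies weak approximation.
\item\label{main-R} The natural map $X(\bQ)/R\to \pi_0(X(\bR))$ is bijective.
\end{enumerate}
\end{thm}

\begin{cor}\label{Luroth}
The variety $X_\bQ$ of Theorem \ref{main} is unirational and is not stably rational. Unirational varieties over $\bQ$ with good reduction at every prime fall into infinitely many stable birational equivalence classes.
\end{cor}

For $s=2$, the scheme $X$ has relative dimension $23$. Writing $q$ for the $E_8$ quadratic form, it is a model of the variety
\[
q(u)=x,\qquad q(v)=y(1-x),\qquad q(w)=y(1-y)(y-x)
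\]
with coordinates $(x,y)\in\bA^2$ and $u,v,w\in \bA^8$.

These examples satisfy the Hasse principle, and we do not settle Dalawat's question over $\bZ$. However, the same construction gives a negative answer as soon as one prime is inverted, whichever prime it is.

\begin{thm}\label{Hasse}
For every prime $p$, there exists a smooth projective scheme $X$ over $\bZ[1/p]$ with geometrically rational fibers which has points over every completion of $\bQ$ and no point over $\bQ$.
\end{thm}

The proofs rest on the following observation. The quadric $a\,q(u)=z^2$ has points over every $p$-adic field, while it has a real point only if $a>0$. It therefore imposes an inequality at the real place and no condition elsewhere. Quadric bundles were used in this way by Colliot-Th\'el\`ene, P\'al and Skorobogatov \cite{CPS}, without control of the bad primes. Here we take $a$ to be a unit on the complement of a relative normal crossings divisor. Then the quadric bundle extends to a smooth family over a root stack along this divisor, also in characteristic two. The stabilizers of the total space are finite diagonalizable group schemes, and a theorem of Bergh \cite{Be} removes them without creating bad reduction.

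It then remains to choose the inequalities. For Theorem \ref{main}, they single out two pentagons of $\overline{M}_{0,5}(\bR)$ whose closures are disjoint. For Theorem \ref{Hasse}, we combine one inequality with a reciprocity argument of the kind introduced by Iskovskikh \cite{Is}.

\section{Smooth models of families over root stacks}\label{models}

Throughout this section, $\Lambda$ denotes the ring $\bZ$ or $\bZ[1/p]$. We first recall Bergh's destackification theorem in the form which we need. Let $\cY$ be an algebraic stack which is smooth over $\Lambda$. A \emph{smooth stacky blow-up} of $\cY$ is either the blow-up along a closed substack which is smooth over $\Lambda$ and everywhere of positive codimension, or a root stack along components of a relative simple normal crossings divisor.

\begin{thm}[\cite{Be}, Theorem 1.2]\label{Bergh}
Let $\cY$ be an algebraic stack which is smooth and of finite presentation over $\Lambda$, with finite inertia and diagonalizable stabilizers. Then there is a finite sequence of smooth stacky blow-ups $\cY'\to\cdots\to\cY$ such that the coarse space of $\cY'$ is smooth over $\Lambda$.
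\end{thm}

The orders of the stabilizers are not required to be invertible in $\Lambda$, and this is essential for us. The following standard lemma takes care of projectivity.

\begin{lem}\label{proj}
Let $\cY$ be a proper algebraic stack over $\Lambda$ with finite diagonal and diagonalizable stabilizers, whose coarse space $Y$ is projective over $\Lambda$. Let $\cY'\to\cY$ be a root stack, or a representable proper morphism with a relatively ample line bundle. Then $\cY'$ has the same properties as $\cY$.
\end{lem}
\begin{proof}
Only the projectivity of the coarse space $Y'$ of $\cY'$ needs an argument. For a root stack we have $Y'=Y$. In the other case, choose a finite surjection $Z\to\cY$ from a scheme (\cite[Theorem 2.7]{EHKV}) and put $Z'=Z\times_\cY\cY'$. The maps $Z\to Y$ and $Z'\to Y'$ are finite and surjective. Twisting the relatively ample line bundle by a high power of an ample line bundle on $Y$, we get a line bundle $\cH$ on $\cY'$ whose pull-back to $Z'$ is ample. All stabilizers act trivially on the fibers of some power of $\cH$, so this power descends to $Y'$ (\cite[Theorem 10.3]{Al}). The descended line bundle is ample, because it becomes so on a finite cover.
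\end{proof}

By a \emph{good pair} over $\Lambda$ we mean a pair $(B,D)$ of the following kind. The scheme $B$ is smooth and projective over $\Lambda$ with geometrically connected fibers, and $D=\sum_i D_i$ is a sum of distinct prime divisors such that, for every $j\geq 1$, any intersection of $j$ of them is empty or smooth over $\Lambda$ of codimension $j$. We put $U=B\setminus D$. A product of good pairs is again a good pair.

Fix a good pair and an even integer $n>0$. Let $\cB\to B$ be the fiber product of the $n$-th root stacks along the divisors $D_i$ (see \cite{Ca}). Near a point lying on exactly $j$ components, with local equations $z_1,\ldots,z_j$, it is the quotient stack
\[
[\,\Spec(\cO_B[w_1,\ldots,w_j]/(w_1^n-z_1,\ldots,w_j^n-z_j))\,/\,\mu_n^j\,].
\]
Since $z_1,\ldots,z_j$ are part of a system of \'etale coordinates over $\Lambda$, the scheme inside the brackets is smooth over $\Lambda$. Hence $\cB$ is smooth over $\Lambda$. It is proper, has finite diagonal and diagonalizable stabilizers, and has coarse space $B$. The map $\cB\to B$ is an isomorphism over $U$, and the pull-back of $D_i$ is $n\cD_i$ for a Cartier divisor $\cD_i$ on $\cB$.

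\begin{prop}\label{model}
Let $\cV\to\cB$ be a representable smooth proper morphism with geometrically connected fibers and a relatively ample line bundle, and let $V$ be its restriction to $U$. Then there exist a smooth projective $\Lambda$-scheme $X$ with geometrically connected fibers, a morphism $f:X\to B$ and a proper $U$-morphism
\[
g:f^{-1}(U)\to V
\]
which is birational on every fiber over $\Spec(\Lambda)$.
\end{prop}
\begin{proof}
The stack $\cV$ is smooth and proper over $\Lambda$, with finite inertia. Its stabilizers are closed subgroup schemes of those of $\cB$, so they are diagonalizable. Let $\cV'\to\cV$ be given by Theorem \ref{Bergh} and let $X$ be the coarse space of $\cV'$. Then $X$ is smooth over $\Lambda$, and it is projective by repeated use of Lemma \ref{proj}. The universal property of coarse spaces gives $f$ and $g$, and $g$ is proper because $f$ is.

A smooth stacky blow-up restricts to an isomorphism between open substacks which are dense in every fiber over $\Spec(\Lambda)$. Hence some open subscheme of $V$, dense in every fiber, is identified through $g$ with an open subscheme of $X$ which is also dense in every fiber. As the fibers of $V$ are geometrically irreducible, so are those of $X$.
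\end{proof}

Next we describe the families to which the proposition will be applied. Let $a\in\cO(U)^\times$. Its divisor on $B$ is of the form $\sum_i m_iD_i$. Put $\cL_a=\cO_\cB(\sum_i m_i\cD_i)$. Multiplication by $a$ is an isomorphism
\begin{equation}\label{triv}
a:\cL_a^{\otimes n}\to\cO_\cB.
\end{equation}

Let $q(u)=(u,u)/2$ be the integral quadratic form of the $E_8$ lattice. It is positive definite, its bilinear form is unimodular, and over $\bQ$ it is isomorphic to the sum of eight squares. It is isotropic over $\bF_p$ and $\bQ_p$ for every $p$, and hence over every totally imaginary number field.

For a non-empty finite subset $A$ of $\cO(U)^\times$, we define a quadric bundle $Q_A\subseteq\bP^{8|A|}_U$ by
\[
Q_A:\quad \sum_{a\in A}a\,q(u_a)=z^2,
\]
where each $u_a$ is a vector of eight variables.

\begin{lem}\label{quadric}
\begin{enumerate}
\item\label{quadric-ext} The scheme $Q_A$ extends to a smooth quadric bundle $\cQ_A\to\cB$.
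\item\label{quadric-real} The fiber of $Q_A$ at $b\in U(\bR)$ has a real point if and only if $a(b)>0$ for some $a\in A$. In this case, its real locus is connected.
\item\label{quadric-pt} Let $F$ be a field and $b\in U(F)$. If $q$ represents $a(b)$ over $F$ for some $a\in A$, then the fiber of $Q_A$ at $b$ has an $F$-point and is rational over $F$. This applies in particular if $q$ is isotropic over $F$.
\end{enumerate}
\end{lem}
\begin{proof}
For (\ref{quadric-ext}), we let the entries of $u_a$ be sections of $\cL_a^{\otimes n/2}$ and let $z$ be a section of $\cO_\cB$. By (\ref{triv}), the equation defines a quadric in a projective bundle over $\cB$. After trivializing the line bundles, every geometric fiber is given by $\sum_a c_a\,q(u_a)=z^2$ with all $c_a\neq 0$. The bilinear form of $q$ is non-degenerate in every characteristic, so a singular point would have $u_a=0$ for all $a$. The equation then gives $z=0$, which is impossible.

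In (\ref{quadric-real}), the quadratic form has signature $(8m,8m'+1)$, where $m$ is the number of $a\in A$ with $a(b)>0$ and $m'=|A|-m$. For $m=0$ it is definite. For $m>0$, the real locus is $(S^{8m-1}\times S^{8m'})/\{\pm 1\}$. This is connected, also when $m'=0$.

For (\ref{quadric-pt}), suppose $a(b)=q(v)$. Setting $u_a=v$, $z=a(b)$ and all other variables equal to zero gives an $F$-point. A smooth quadric of positive dimension with an $F$-point is rational. Finally, a non-degenerate isotropic form represents every element of $F$.
\end{proof}

\section{Real components and rational points}\label{proofs}

We now prove the results stated in Section \ref{intro}. We begin by recalling why real components are birational invariants.

\begin{lem}\label{birational}
Let $g:Y'\to Y$ be a proper birational morphism of smooth varieties over $\bR$. Then $Y'(\bR)\to Y(\bR)$ is surjective and induces a bijection on connected components.
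\end{lem}
\begin{proof}
The map $g$ is an isomorphism over the complement of a closed subset $Z$ of codimension at least two. Removing $Z(\bR)$ from a component of the manifold $Y(\bR)$ leaves a dense connected subset. Moreover $g^{-1}(Z)(\bR)$ is nowhere dense in $Y'(\bR)$. Thus the inverse image of a component has a dense connected subset, and so it is connected. The image of $Y'(\bR)$ is closed and dense, which gives the surjectivity.
\end{proof}

Let $(B,D)$ be a good pair over $\bZ$ and let $\cA$ be a finite collection of non-empty finite subsets of $\cO(U)^\times$. We take $n=2$ and let $\cV$ be the fiber product over $\cB$ of the quadric bundles $\cQ_A$ for $A\in\cA$. Let $V$, $X$ and $f$ be as in Proposition \ref{model}, and put
\[
\Omega=\{b\in U(\bR)\mid \text{every $A\in\cA$ contains some $a$ with $a(b)>0$}\}.
\]

\begin{prop}\label{components}
Suppose that the connected components $\Pi$ of $\Omega$ have pairwise disjoint closures $\overline{\Pi}$ in $B(\bR)$. Then $\Pi\mapsto X(\bR)\cap f^{-1}(\overline{\Pi})$ is a bijection $\pi_0(\Omega)\to\pi_0(X(\bR))$.
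\end{prop}
\begin{proof}
By Lemma \ref{quadric} (\ref{quadric-real}), the proper map $V(\bR)\to U(\bR)$ has image $\Omega$ and connected fibers over $\Omega$. Together with Lemma \ref{birational}, this shows that the components of $f^{-1}(U)(\bR)$ are the non-empty sets $X(\bR)\cap f^{-1}(\Pi)$. There are finitely many of them, and their union is dense in $X(\bR)$. Their closures are therefore connected sets which cover $X(\bR)$. These closures are disjoint, since they lie over the disjoint sets $\overline{\Pi}$.
\end{proof}

Let $(x,y)$ be the affine coordinates on $\bP^1_\bZ\times\bP^1_\bZ$, and let $B_1$ be the blow-up of this scheme along the three disjoint sections $(0,0)$, $(1,1)$ and $(\infty,\infty)$. This is the moduli space $\overline{M}_{0,5}$. Consider the three exceptional divisors and the strict transforms of the seven divisors
\[
x=0,1,\infty,\qquad y=0,1,\infty,\qquad x=y.
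\]
The points $0$, $1$ and $\infty$ stay distinct in every characteristic, so $B_1$ and the sum of these ten divisors form a good pair over $\bZ$. The functions
\begin{equation}\label{units}
x,\quad y,\quad 1-x,\quad 1-y,\quad y-x
\end{equation}
are units on the complement $U_1$ of the divisors.

\begin{lem}\label{pentagons}
The subset of $U_1(\bR)$ defined by
\[
x>0,\qquad y(1-x)>0,\qquad y(1-y)(y-x)>0
\]
is the union of the two convex sets
\[
\Pi_+=\{0<x<y<1\},\qquad \Pi_-=\{x>1,\ y<0\}.
\]
Their closures in $B_1(\bR)$ are disjoint.
\end{lem}
\begin{proof}
If $y>0$, the first two inequalities say $0<x<1$, and the third then says $x<y<1$. If $y<0$, the first two say $x>1$, and the third is automatic. A point of $\bP^1(\bR)^2$ in the closure of $\Pi_+$ satisfies $0\leq x\leq y\leq 1$. If it were also in the closure of $\Pi_-$, we would have $x=1$ and $y=0$, a contradiction. So the closures are disjoint even before blowing up.
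\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $k=s-1$ and $B=B_1^k$. Then $U=U_1^k$ is open in $\bA^{2k}$, with coordinates $(x_i,y_i)_{1\leq i\leq k}$. Let $\cA$ consist of the $3k$ singletons
\[
\{x_i\},\quad \{y_i(1-x_i)\},\quad \{y_i(1-y_i)(y_i-x_i)\}\qquad (1\leq i\leq k)
\]
and the $k-1$ pairs $\{y_i,-y_{i+1}\}$ for $1\leq i<k$. The resulting scheme $X$ is smooth and projective over $\bZ$, with geometrically connected fibers of dimension
\[
2k+7\cdot 3k+15(k-1)=38s-53.
\]

By Lemma \ref{pentagons}, the singletons cut out $(\Pi_+\cup\Pi_-)^k$. The $i$-th pair removes the points with $y_i<0<y_{i+1}$. Hence $\Omega$ is the union of the $s$ convex sets $\Pi_+^j\times\Pi_-^{k-j}$ for $0\leq j\leq k$, and their closures are disjoint. Proposition \ref{components} gives the assertion (\ref{main-real}).

For the assertion (\ref{main-uni}), consider the dominant rational map $\bA^2_\bQ\dashrightarrow U_{1,\bQ}$ defined by
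\[
x=\frac{t_1^2}{1+t_1^2+t_2^2},\qquad y=\frac{t_1^2+t_2^2}{1+t_1^2+t_2^2}.
\]
The non-zero sums of four squares in a field form a multiplicative group. Thus the five functions (\ref{units}) pull back to sums of four squares. Take the product of $k$ copies of this map. Every $A\in\cA$ contains a product of functions of the form (\ref{units}), and the pull-back of this product is represented by $q$. By Lemma \ref{quadric} (\ref{quadric-pt}), the pull-back of $V_\bQ$ is rational. It dominates $V_\bQ$, which is birational to $X_\bQ$.

If $F$ is one of the fields in the assertion (\ref{main-rat}), then $q$ is isotropic over $F$. So the generic fiber of $V_F\to U_F$ is rational by Lemma \ref{quadric} (\ref{quadric-pt}). Since $U_F$ is rational, so are $V_F$ and $X_F$.

For the assertion (\ref{main-wa}), it suffices to treat $V_\bQ$, because weak approximation is a birational invariant of smooth varieties. Take local points of $V$ at finitely many places, including the real one, and approximate their images in $U$ by a point $b\in U(\bQ)$. Since $V\to U$ is smooth, the fiber $V_b$ has local points close to the given ones. It is a product of smooth quadrics, and it has points over $\bR$ and over every $\bQ_p$. By the Hasse--Minkowski theorem it has a rational point. It is therefore rational and satisfies weak approximation, and the assertion follows.

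We turn to the assertion (\ref{main-R}). The map is well defined since $\bP^1(\bR)$ is connected, and it is surjective by (\ref{main-wa}). Let $P_0,P_1\in X(\bQ)$ lie in the same real component, so that $f(P_0),f(P_1)\in\overline{\Pi}$ for a component $\Pi$ of $\Omega$. We will find a morphism $\bP^1_\bQ\to X_\bQ$ sending $0$ to $P_0$ and $1$ to $P_1$.

Let $V^\circ$ be a dense open subset of $V_\bQ$ over which $g$ is an isomorphism. As $X$ is smooth, there is a point $\xi_0\in X(\bQ[[t^2]])$ which specializes to $P_0$ and whose generic point lies in $V^\circ$. Put $b_0=f(\xi_0)\in U(\bQ((t^2)))$. Order $\bQ((t^2))$ by the sign of the leading coefficient. Every $Q_A$ has a point over $b_0$, so every $A\in\cA$ contains some $a$ with $a(b_0)>0$.

Truncate the coordinates of $b_0$ at a high order, to get a tuple $\beta$ of Laurent polynomials in $t^2$. The leading terms of the functions (\ref{units}) are unchanged. Hence there is $\delta>0$ with $\beta(\tau)\in\Omega$ for all real $\tau$ satisfying $0<|\tau|<\delta$. Since $\beta$ is even, these points lie in a single component of $\Omega$. For a high enough truncation they tend to $f(P_0)$ in $B(\bR)$ as $\tau\to 0$, so this component is $\Pi$. Put
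\[
v_0(t)=\beta\Bigl(\frac{t}{1+ct^{2M}}\Bigr),
\]
where we first choose a large integer $M$ and then an integer $c>0$ so large that $|\tau|/(1+c\tau^{2M})<\delta$ for all $\tau\in\bR$. Then $v_0\in\bQ(t)^{2k}$ maps $\bR\setminus\{0\}$ into $\Pi$, and it can be made as close to $b_0$ as we wish in the $t$-adic topology. Using $P_1$ and the parameter $t-1$ instead, we get $\xi_1$, $b_1$ and $v_1$ with the corresponding properties at $t=1$. For a large integer $N$, put
\[
v=\frac{(1-t)^{2N}v_0+t^{2N}v_1}{(1-t)^{2N}+t^{2N}}.
\]
This is a $\bQ(t)$-point of $U$ which is close to $b_0$ at $t=0$ and to $b_1$ at $t=1$. Since $\Pi$ is convex, it maps $\bR\setminus\{0,1\}$ into $\Pi$.

Every $A\in\cA$ contains a function $a$ which is positive on the whole of $\Pi$. Landau's theorem \cite{La} states that an element of $\bQ(t)$ which is non-negative wherever it is defined on $\bR$ is a sum of eight squares in $\bQ(t)$. So $q$ represents $a(v)$ over $\bQ(t)$. By Lemma \ref{quadric} (\ref{quadric-pt}), the fiber $V_v$ is a smooth rational variety over $\bQ(t)$. Since $V\to U$ is smooth, this fiber has a $\bQ((t))$-point close to $\xi_0$ and a $\bQ((t-1))$-point close to $\xi_1$. Weak approximation for $V_v$ gives a $\bQ(t)$-point close to both. If the approximations are fine enough, this point lies in $V^\circ$ and extends to a morphism $\bP^1_\bQ\to X_\bQ$ with the required values at $0$ and $1$. The proof of Theorem \ref{main} is complete.
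\end{proof}

\begin{proof}[Proof of Corollary \ref{Luroth}]
By Lemma \ref{birational} and resolution of singularities, the number of real components is a birational invariant of smooth projective varieties over $\bR$. It does not change on taking a product with a projective space. Now apply Theorem \ref{main} (\ref{main-real}) and (\ref{main-uni}).
\end{proof}

\begin{rmk}
There is no such example among smooth projective schemes $X$ over $\bZ$ of relative dimension two with $X(\bC)$ connected and $H^1(X(\bC),\bF_2)=0$. Indeed, we have $h^{2,0}=0$ by \cite{Ab,Fo}. So $H^2(X(\bC),\bQ)$ is spanned by divisor classes, and these are Galois invariant by Minkowski's theorem. Complex conjugation thus acts on $H^2(X(\bC),\bQ)$ as $-1$, and the Lefschetz formula gives $\chi(X(\bR))=2-b_2$. By the Smith inequality, the sum of the mod $2$ Betti numbers of $X(\bR)$ is at most $2+b_2$. Adding the two relations, we get $4\,|\pi_0(X(\bR))|\leq 4$.
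\end{rmk}

Finally we prove Theorem \ref{Hasse}. Put $\Lambda=\bZ[1/p]$. Let $L=\bQ(\mu_p)$ if $p$ is odd and $L=\bQ(\mu_4)$ if $p=2$. This is a totally imaginary cyclic extension of $\bQ$, unramified outside $p$, of even degree $n$. For a place $v$ of $\bQ$, we call an element of $\bQ_v^\times$ a \emph{norm} if it is a norm from $L\otimes\bQ_v$. The group of norms at $p$ is $p^\bZ(1+p\bZ_p)$ for odd $p$ and $2^\bZ(1+4\bZ_2)$ for $p=2$.

Let $\Psi_j\in\bZ[t]$ be the minimal polynomial of $2\cos(2\pi/p^j)$, and put
\[
F_1=\Psi_4\Psi_5,\qquad F_2=\Psi_6\Psi_7.
\]
These are monic polynomials without rational roots, and their degrees are divisible by $n$.

\begin{lem}\label{cyclotomic}
\begin{enumerate}
\item\label{cyc-disc} The discriminant of $F_1F_2$ is a unit of $\Lambda$.
\item\label{cyc-p} For every $\tau\in\bQ_p$, the element $F_1(\tau)$ is a norm.
\item\label{cyc-real} There is $\tau\in\bR$ with $F_1(\tau)<0$ and $F_2(\tau)<0$.
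\end{enumerate}
\end{lem}
\begin{proof}
The difference of two distinct roots of $F_1F_2$ has the form
\[
(\zeta+\zeta^{-1})-(\eta+\eta^{-1})=\zeta^{-1}(1-\zeta\eta)(1-\zeta\eta^{-1}),
\]
where $\zeta$ and $\eta\neq\zeta^{\pm 1}$ are roots of unity of $p$-power order. It is a unit away from $p$, which proves (\ref{cyc-disc}).

For (\ref{cyc-p}), suppose first that $p$ is odd. Let $v_p$ be the valuation with $v_p(p)=1$. Every root $\theta$ of $F_1$ satisfies $0<v_p(\theta-2)<1$, and we have $\Psi_4(2)=\Psi_5(2)=p$. If $v_p(\tau-2)\leq 0$, then $F_1(\tau)$ lies in $(\tau-2)^{\deg F_1}(1+p\bZ_p)$. Otherwise it lies in $p^2(1+p\bZ_p)$. In both cases it is a norm.

For $p=2$, we have $\Psi_4=t^4-4t^2+2$ and $\Psi_5=\Psi_4^2-2$. If $\tau\in 2\bZ_2$, then $\Psi_4(\tau)$ and $\Psi_5(\tau)$ are both congruent to $2$ modulo $8$. If $\tau\in\bZ_2^\times$, they are both congruent to $-1$ modulo $4$. If $\tau\notin\bZ_2$, then $F_1(\tau)$ lies in $\tau^{12}(1+4\bZ_2)$, since $F_1$ is a polynomial in $t^2$. In each case $F_1(\tau)$ is a norm.

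For (\ref{cyc-real}), note that the largest root of $F_1$ is $2\cos(2\pi/p^5)$ and the next one is $2\cos(4\pi/p^5)$. The polynomial $F_1$ is negative between them. This interval contains the simple root $2\cos(2\pi(p+1)/p^6)$ of $F_2$, so $F_2$ changes sign on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hasse}]
Let $B=\bP^1_\Lambda$ and let $D$ be the sum of $\{F_1F_2=0\}$ and the section at infinity. This is a good pair by Lemma \ref{cyclotomic} (\ref{cyc-disc}). Form the stack $\cB$ with $n=[L:\bQ]$, and put $a=F_1F_2$. Fix a generator $\sigma$ of the Galois group of $L/\bQ$. On the vector bundle
\[
\bigoplus_{i=0}^{n-1}\cO_L[1/p]\otimes_\Lambda\cL_a^{\otimes i},
\]
define a multiplication by the isomorphism (\ref{triv}) and the rule $e\lambda=\sigma(\lambda)e$ for $\lambda\in\cO_L[1/p]$ and local sections $e$ of $\cL_a$. Locally this is the cyclic algebra attached to an \'etale cyclic extension and a unit, so it is an Azumaya algebra on $\cB$. Let $\cV$ be the fiber product over $\cB$ of its Severi--Brauer scheme and the quadric bundle $\cQ_{\{-F_1\}}$. Proposition \ref{model} gives a smooth projective $\Lambda$-scheme $X$. Its geometric fibers are rational, since over an algebraically closed field the cyclic extension splits and $q$ is isotropic.

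Let $v$ be a place of $\bQ$ and $\tau\in U(\bQ_v)$. By Lemma \ref{quadric}, the fiber $V_\tau$ has a $\bQ_v$-point if and only if
\begin{equation}\label{local}
\text{$F_1(\tau)F_2(\tau)$ is a norm, and moreover $F_1(\tau)<0$ if $v$ is real.}
\end{equation}
At a finite place, $F_1(\tau)F_2(\tau)$ is an $n$-th power when $|\tau|_v$ is large, so (\ref{local}) can be satisfied. At the real place, it can be satisfied by Lemma \ref{cyclotomic} (\ref{cyc-real}). As $V$ is smooth, its $\bQ_v$-points are then Zariski dense. Hence $X(\bQ_v)\neq\emptyset$ for every $v$.

Suppose that $P\in X(\bQ)$, and put $\tau=f(P)$. Since $f^{-1}(U)(\bR)$ is dense in $X(\bR)$, the point $\tau$ lies in the closure of the set $\{F_1<0\}$, which is contained in $[-2,2]$. So $\tau\neq\infty$. As $F_1F_2$ has no rational root, we get $\tau\in U(\bQ)$. Thus $g(P)$ is a rational point of $V_\tau$, and (\ref{local}) holds at every place.

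We claim that $F_1(\tau)$ is a norm at every prime $l$. For $l=p$, this is Lemma \ref{cyclotomic} (\ref{cyc-p}). For $l\neq p$, the extension $L$ is unramified at $l$, so every element whose valuation is divisible by $n$ is a norm. This proves the claim if $\tau\notin\bZ_l$. If $\tau\in\bZ_l$, then one of $F_1(\tau)$ and $F_2(\tau)$ is a unit by Lemma \ref{cyclotomic} (\ref{cyc-disc}), and hence a norm. Their product is a norm by (\ref{local}), so both are norms. The claim follows.

On the other hand, $F_1(\tau)$ is negative, so it is not a norm at the real place. The cyclic algebra $(L/\bQ,\sigma,F_1(\tau))$ is therefore non-split at exactly one place of $\bQ$. This contradicts the reciprocity law for the Brauer group, and we conclude that $X(\bQ)=\emptyset$.
\end{proof}

\end{document}
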